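\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{\bf Chromatic Zeros Below the Dobrushin Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sokal proved that the chromatic zeros of a graph of maximum degree $r$ satisfy
$|q|<7.97\,r$, and suggested, by analogy with the Dobrushin uniqueness theorem,
that $2r$ might be enough. The best constant in the literature is $4.25$.
I prove three results:
(a) There is an absolute constant $c<2$ such that the chromatic zeros of every
such graph satisfy $|q|<cr$.
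(b) For graphs with few four-cycles, including all graphs of girth at least
five when $r$ is large, they satisfy $|q|<3r/2$.
(c) For the Potts model in the whole complex antiferromagnetic regime, the
optimal constant in terms of weighted degree lies between $3.06$ and
$2e\approx5.44$; the previous upper bound was $6.91$.
\end{abstract}

\section{Introduction}\label{sec1}

An antiferromagnetic Potts model with many spin states is disordered even at
zero temperature. How many states are needed depends on the underlying graph.
One way to pose this question is to treat the number of states as a complex
variable, and to ask how far from the origin the partition function can vanish.

Let $G=(V,E)$ be a finite loopless graph with complex edge weights $v_e$. For a
positive integer $q$, the {\bf Potts partition function} is
\begin{equation}\label{defZ}
 Z_G(q,\{v_e\})=\sum_{\sigma\colon V\to\{1,\dots,q\}}\ \prod_{e=xy\in E}
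 \bigl[1+v_e\,\delta(\sigma_x,\sigma_y)\bigr].
\end{equation}
It is a monic polynomial in $q$ of degree $|V|$ \cite{FK}, and so makes sense
for all $q\in\C$. When every $v_e$ equals $-1$ it counts proper colorings and is
the {\bf chromatic polynomial} $P_G(q)$. The weights are in the {\bf complex
antiferromagnetic regime} if $|1+v_e|\le1$ for all $e$, and the {\bf maximum
weighted degree} is
\[
 \Delta=\max_{x\in V}\sum_{e\ni x}|v_e|.
\]
Two parallel edges can be replaced by one of weight $(1+v)(1+v')-1$. This
preserves the regime and does not increase $\Delta$, so all graphs will be taken
to be simple. I write $N(x)$ for the set of neighbors of $x$, and
$N[x]=N(x)\cup\{x\}$. Throughout, the integer $r\ge1$ is an upper bound on the
degrees.

In the Yang--Lee picture \cite{YL}, the limiting free energy can be singular
only where zeros of the finite-volume partition functions accumulate. Without a
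restriction on the graph, chromatic zeros are dense in $\C$ \cite{SokalDense}.
With a bound on the degree they are confined to a disc, and the radius of that
disc is the subject of this paper.

\section{Is the Dobrushin Threshold a Barrier?}\label{sec2}

Three lines of earlier work bear on this question.

1) Sokal \cite{SokalAllThat,SokalBounds} used a polymer expansion to show that,
in the complex antiferromagnetic regime, the zeros of $Z_G$ satisfy
$|q|<7.963907\,\Delta$. The constant was lowered to $6.907652$ by Fern\'andez
and Procacci \cite{FP}; see \cite{JPS} for the weighted statement.

2) For the chromatic polynomial, Jenssen, Patel and Regts \cite{JPR} obtained
$5.94\,r$ from Whitney's broken-circuit theorem, and Bencs and Regts \cite{BR}
improved this to $4.25\,r$. The latter paper also gives $3.60\,r$ for graphs of
sufficiently large girth. In the other direction, $K_{r,r}$ is reported to have
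zeros of modulus at least $1.59\,r$ for large $r$ \cite[footnote 4]{RS}, and
Royle \cite[Conjecture 6.6]{Royle} conjectures that it is extremal.

3) For {\em integer} $q>2r$, Dobrushin's criterion gives uniqueness of the Gibbs
measure \cite{SS}. This led Sokal \cite[Section 4]{SokalAllThat} to propose $2r$
as a possible radius. For integer $q$ the threshold has since been crossed, both
for mixing \cite{Vigoda} and for zeros in the temperature variable
\cite{ShaoShi}. Those results do not locate zeros in the complex $q$-plane.

My main result is that the threshold can be crossed there as well.

\begin{theorem}\label{thm1}
There is an absolute constant $c<2$ such that, for every $r\ge1$ and every
loopless graph $G$ of maximum degree at most $r$, all zeros of $P_G(q)$ lie in
the disc $|q|<cr$.
\end{theorem}

The proof is effective, but the gap $2-c$ that it gives is extremely small, and
I have not evaluated it. A much larger gap is available when short cycles are
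scarce.

\begin{theorem}\label{thm2}
There is an absolute constant $p>0$ with the following property. If $G$ has
maximum degree at most $r$, and at most $pr^3$ closed walks of length four start
at each vertex, then all zeros of $P_G(q)$ lie in the disc $|q|<3r/2$.
\end{theorem}

A graph without four-cycles has at most $2r^2$ such walks at each vertex, so it
is covered as soon as $r\ge2/p$. Note that $3/2$ is below the value reported for
$K_{r,r}$. The method also improves Sokal's theorem in its original generality,
where the constant $2$ turns out to be unattainable.

\begin{theorem}\label{thm3}
{\rm(a)} In the complex antiferromagnetic regime, all zeros of $Z_G(q,\{v_e\})$
satisfy $|q|\le2e\Delta$.

{\rm(b)} The constant $2e$ cannot be replaced by any number smaller than
$1/(1-\sin\vartheta)\approx3.064$, where $\vartheta$ is the real solution of
$\cos\vartheta=\vartheta$.
\end{theorem}

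The idea is to regard a single color class as a lattice gas. By symmetry among
the colors, its density at each vertex is $1/q$. I use this fact to eliminate
the fugacity, as in Groeneveld's approach to the virial expansion (see
\cite{Jansen}). Section~\ref{sec3} makes the elimination exact on a finite graph
and for complex $q$. The outcome is a linear system of Kirkwood--Salsburg type,
and $Z_G\ne0$ whenever that system is a contraction. Section~\ref{sec4} shows
that it contracts for $|q|>2r$. To go further, I measure the influence of one
part of the graph on another by a random walk. If four-cycles are rare, the walk
seldom returns, and this gives Theorem~\ref{thm2}. In general there is a
dichotomy: either a neighborhood yields a definite gain, or it resembles a
neighborhood in $K_{r+1}$ or $K_{r,r}$ and the walk soon traps itself. This
gives Theorem~\ref{thm1}.

\section{A Criterion for Nonvanishing}\label{sec3}

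Fix $q\ne0$ and put $Q=|q|$. Let $\mathcal A$ be the commutative algebra
generated by variables $z_x$ ($x\in V$) subject to $z_x^2=0$. Its elements with
constant term $1$ have arbitrary complex powers, given by the terminating
binomial series. Define
\[
 I=\sum_{U\subseteq V}\ \prod_{x\in U}z_x\prod_{e\subseteq U}(1+v_e),
 \qquad
 \av f=\text{coefficient of }\prod_{x\in V}z_x\text{ in }fI^q .
\]
Then $\av1=Z_G(q,\{v_e\})$. For positive integers $q$ this is \eqref{defZ} sorted
by color classes, and both sides are polynomials in $q$. The identity is
classical; see \cite{ScottSokalExp}.

Let $\theta_x$ be the algebra homomorphism that sets $z_x=0$, and let
$\rho_x=(I-\theta_xI)/I$. Elements of $\mathcal A$ will be identified with the
operators of multiplication by them. For linear operators $L,L'$ on $\mathcal A$,
write $L\equiv L'$ if $\av{Lf}=\av{L'f}$ for all $f$. Such a relation may be
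multiplied by any operator on the {\em right}, but not in general on the left.

\begin{lemma}\label{lemSD}
$q\rho_x\equiv\theta_x$.
\end{lemma}

\begin{proof}
The operator $1-\theta_x=z_x\,\partial/\partial z_x$ is a derivation that
preserves the top coefficient. Applying it to $fI^q$ gives
$\av f=\av{(1-\theta_x)f}+q\av{\rho_xf}$.
\end{proof}

An {\em alphabet} is an indexed family of operators, called {\em letters}, each
with a positive weight and a {\em site} in $V$. It always contains the
$\theta_x$, with weight $1$ and site $x$; the other letters are {\em proper}.
A {\em word} is a product of letters, possibly empty, and its weight is the
product of their weights. For $U\subseteq V$ put
\[
 \|L\|_U=\inf\sum_i|c_i|\wt(W_i),
\]
where the infimum runs over finite relations $L\equiv\sum_ic_iW_i$ whose letters
all have their sites in $U$. Write $\|L\|=\|L\|_V$. These quantities are
subadditive, and $\|LW\|_U\le\|L\|_U\wt(W)$ for every word $W$ with sites in $U$.

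\begin{lemma}\label{lemMax}
Suppose that
\begin{itemize}
\item[\rm(i)] for each proper letter $L$ and each $y\in V$, the operator
 $\theta_yL$ is zero or equals $L'\theta_y$ for a proper letter $L'$ with
 $\wt(L')\le\wt(L)$;
\item[\rm(ii)] $M=\sup_W|\av{W1}|/\wt(W)$, taken over all words, is finite and
 nonzero;
\item[\rm(iii)] for some $\lambda<1$, every proper letter satisfies
 $\|L\|\le\lambda\wt(L)$.
\end{itemize}
Then $Z_G(q,\{v_e\})\ne0$.
\end{lemma}

\begin{proof}
Suppose $\av1=0$. By (i), the letters $\theta_y$ in a word can be moved to its
right end, where they fix $1$. So $M$ is also the supremum over words $W=LW'$
that begin with a proper letter. For these,
$|\av{W1}|\le M\|L\|\wt(W')\le\lambda M\wt(W)$. Thus $M\le\lambda M$,
contradicting (ii).
\end{proof}

Since $\rho_x$ is $z_x$ times an element with constant term $1$, we have
$\av{\prod_x\rho_x}=1$. Hence $M\ne0$ whenever each $\rho_x$ is a linear
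combination of letters. This holds for all the alphabets below.

\begin{proof}[Proof of Theorem~\ref{thm3}]
(a) For $s\in\C^V$ let $f^s$ be the result of substituting $s_yz_y$ for each
$z_y$ in $f$. Take as proper letters the $q\rho_x^s$ with $\max_y|s_y|\le1$,
each of weight $e$ and site $x$. Condition (i) is clear. A word with more than
$|V|$ proper letters vanishes, so (ii) follows from (i) and compactness.

Let $x$ have neighbors $y_1,\dots,y_k$, joined to it by edges of weights
$v_1,\dots,v_k$. Let $t_j\in\C^V$ equal $0$ at $x$, $1+v_i$ at $y_i$ for $i<j$,
and $1$ elsewhere, and put $t=t_{k+1}$. Then $\rho_x=z_xI^t/I$, so that
$\rho_x^s=s_x\rho_x\,I^{st}I/(I^sI^t)$, with products of vectors taken
coordinatewise. We have $I^{st_{j+1}}=I^{st_j}(1+v_j\rho_{y_j}^{st_j})$, and any
two multiples of $z_{y_j}$ have product zero. Lemma~\ref{lemSD} therefore gives
\[
 q\rho_x^s\;\equiv\;s_x\,\frac{I^{st}\,I^{t_1}}{I^{st_1}\,I^{t}}\,\theta_x
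 \;=\;s_x\prod_{j=1}^k
 \Bigl[1+v_j\bigl(\rho_{y_j}^{st_j}-\rho_{y_j}^{t_j}\bigr)\Bigr]\theta_x .
\]
Thus $\|q\rho_x^s\|\le\exp(2e\Delta/Q)$, and (iii) holds when $Q>2e\Delta$.

(b) Take $K_n$ with all $v_e=-2$, so that $\Delta=2(n-1)$. Its partition
function $Z_n(q)$ is $n!$ times the coefficient of $t^n$ in $e^{qg(t)}$, where
$g(t)=\log(\cos t+\sin t)$. Suppose that for infinitely many $n$ all its zeros
satisfy $|q|\le n/R$. For these $n$ the functions
$\psi_n(\zeta)=n^{-1}\log[(\zeta/n)^nZ_n(n/\zeta)]$, with $\psi_n(0)=0$, are
analytic and locally uniformly bounded in $|\zeta|<R$. For small $\zeta>0$,
\[
 e^{n\psi_n(\zeta)}=\frac{n!}{n^n}\,\frac1{2\pi i}
 \oint e^{ng(\zeta\xi)/\zeta}\,\frac{d\xi}{\xi^{n+1}} .
\]
Here $g(\zeta\xi)/\zeta=\xi+O(\zeta)$ uniformly for $|\xi|\le2$. So there is a
real saddle point near $\xi=1$, and on the circle through it the modulus of the
integrand has a unique, nondegenerate maximum there. The saddle-point method
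gives
\[
 \psi_n(\zeta)\to\psi(\zeta)=g(t)/\zeta-\log(t/\zeta)-1,
 \qquad\text{where }\ \zeta=tg'(t)=t\tan(\pi/4-t).
\]
By Vitali's theorem, $g(t(\zeta))=\zeta-\zeta^2\psi'(\zeta)$ extends analytically
to $|\zeta|<R$. But $t\tan(\pi/4-t)$ increases up to a critical point at
$t=\vartheta/2$, where its value is $(1-\sin\vartheta)/2$ and $g'\ne0$. The
derivative of $g(t(\zeta))$ is unbounded as $\zeta$ increases to this value.
Hence $R\le(1-\sin\vartheta)/2$, which proves (b).
\end{proof}

\section{Removing One Neighbor at a Time}\label{sec4}

From now on all $v_e=-1$, so $I$ is the independence polynomial of $G$. For
$S\subseteq V$, let $f^S$ denote $f$ with the variables in $S$ set to zero. The
proper letters with site $x$ will be
\[
 A(x,S)=q\rho_x^S-\theta_x,\qquad
 D(x,R,X)=q\bigl(\rho_x^R-\rho_x^{R\cup X}\bigr)=A(x,R)-A(x,R\cup X),
\]
for $S,R,X\subseteq V$, with weights $a(x,S)$ and $d(x,R,X)$ to be chosen. Note
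that $A(x,S)=-\theta_x$ if $x\in S$, and that $A(x,\emptyset)\equiv0$. Also
$D(x,R,X)=0$ unless a path in $G-R$ joins $x$ to $X$, because $I^R$ factorizes
over the components of $G-R$.

Call the weights {\em admissible} if $a>1$, if $a$ is nonincreasing in $S$ and
$d$ is nonincreasing in $R$, and if $d$ is positive whenever $D\ne0$. (Letters
with $d=0$ are omitted.) Admissible weights satisfy condition (i) of
Lemma~\ref{lemMax}, since
\[
 \theta_yA(x,S)=A(x,S\cup\{y\})\,\theta_y,\qquad
 \theta_yD(x,R,X)=D(x,R\cup\{y\},X)\,\theta_y .
\]
They also satisfy (ii). Indeed, a nonzero word has at most $|V|$ letters $D$. If
it has $l$ letters $A$, expand each as $q\rho-\theta$. Only terms with at most
$|V|$ factors $\rho$ survive, so $|\av{W1}|$ grows at most polynomially in $l$,
while $\wt(W)$ grows exponentially. As the alphabet is finite, {\em to prove
$P_G(q)\ne0$ it suffices to find admissible weights with $\|L\|<\wt(L)$ for
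every proper letter $L$.}

Given a vertex $x$ and a list $y_1,\dots,y_k$ of distinct other vertices, put
\[
 B_j=\{x,y_1,\dots,y_{j-1}\},\qquad \Gamma_j(S)=q^{-1}D(y_j,B_j,S).
\]
The next lemma uses the standard vertex-by-vertex telescoping of independence
polynomials \cite{ScottSokal,Weitz}. It offers two expansions of the same letter.

\begin{lemma}\label{lemExp}
Let $x\notin S$, let $(T,S')$ be either $(N(x),S)$ or $(S,N(x))$, and list $T$ in
any order as $y_1,\dots,y_k$. Then
\begin{equation}\label{expA}
 A(x,S)\equiv\Bigl(\prod_{j=1}^k[1+\Gamma_j(S')]-1\Bigr)\theta_x .
\end{equation}
If $x\notin R\cup X$ and $y_1,\dots,y_k$ lists $N(x)$, then
\begin{equation}\label{expD}
 D(x,R,X)\equiv-\frac1q\sum_{j=1}^k\ \prod_{i<j}[1+\Gamma_i(R\cup X)]
 \prod_{i>j}[1+\Gamma_i(R)]\ D(y_j,R\cup B_j,X)\,\theta_x .
\end{equation}
\end{lemma}

\begin{proof}
Since $\rho_x=z_xI^{N(x)}/I$, we have
$\rho_x^S=\rho_x\,I^{S\cup N(x)}I/(I^SI^{N(x)})$. The last ratio is symmetric in
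$S$ and $N(x)$. So, in either case, Lemma~\ref{lemSD} gives
\[
 q\rho_x^S\equiv
 \frac{I^{S'\cup B_{k+1}}}{I^{S'\cup B_1}}\,\frac{I^{B_1}}{I^{B_{k+1}}}\,\theta_x
 =\prod_{j=1}^k\frac{1-\rho_{y_j}^{S'\cup B_j}}{1-\rho_{y_j}^{B_j}}\ \theta_x .
\]
The $j$th factor is $1+\Gamma_j(S')$ because $z_{y_j}^2=0$. This proves
\eqref{expA}. For \eqref{expD}, telescope the difference of the products for $R$
and $R\cup X$, using $\Gamma_j(R)-\Gamma_j(R\cup X)=-q^{-1}D(y_j,R\cup B_j,X)$.
\end{proof}

The quantity $\|\cdot\|$ need not be submultiplicative. Keeping track of sites
provides a substitute.

\begin{lemma}\label{lemProd}
Let $j_1<\dots<j_l$, let $F_i=\Gamma_{j_i}(S_i)$ for arbitrary sets $S_i$, and
let $U\supseteq B_{j_l+1}$. Then
\[
 \|F_1\cdots F_l\|_U\le\|F_l\|_U\prod_{i<l}\|F_i\|_{B_{j_i+1}} .
\]
\end{lemma}

\begin{proof}
Take a relation $F_1\cdots F_{l-1}\equiv\sum c\,W$ with sites in
$B_{j_{l-1}+1}\subseteq B_{j_l}$. The element $F_l$ does not involve the
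variables in $B_{j_l}$, so it commutes with each $W$. If $F_l\equiv\sum c'W'$,
then
\[
 F_1\cdots F_l\equiv\sum c\,WF_l=\sum c\,F_lW\equiv\sum cc'\,W'W .
\]
The lemma follows by induction on $l$.
\end{proof}

For $y\notin B$ put $\sigma(y,B)=\|A(y,B)\|_{B\cup\{y\}}$, and let
$\gamma_j(S)=Q\|\Gamma_j(S)\|_{B_{j+1}}$. Treating $q\Gamma_j(S)$ either as a
letter $D$ or as a difference of two letters $A$, we get
\begin{equation}\label{gamma}
 \gamma_j(S)\le\min\bigl\{d(y_j,B_j,S),\ a(y_j,S\cup B_j)+\sigma(y_j,B_j)\bigr\}.
\end{equation}
In the two situations of Lemma~\ref{lemExp}, Lemma~\ref{lemProd} now gives
\begin{align}
 \|A(x,S)\|_{T\cup\{x\}}&\le\prod_{j}\Bigl(1+\frac{\gamma_j(S')}Q\Bigr)-1,
 \label{costA}\\
 \|D(x,R,X)\|&\le\frac1Q\prod_{j}\Bigl(1+\frac{\max_S\gamma_j(S)}Q\Bigr)
 \sum_jd(y_j,R\cup B_j,X).\label{costD}
\end{align}

\begin{lemma}\label{lemBasic}
If $1<a\le K$ throughout and $|B|K<Q$, then $1+\sigma(y,B)\le Q/(Q-|B|K)$.
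\end{lemma}

\begin{proof}
Let $\sigma_j\le K$ be the maximum of $\sigma(y,B)$ over pairs with $|B|=j$, and
let $\Pi_j=\prod_{i=1}^j[1+(K+\sigma_i)/Q]$. Using \eqref{costA} with $T=B$, and
then \eqref{gamma}, we find $1+\sigma_j\le\Pi_j$. Hence $K+\sigma_j\le K\Pi_j$
and $\Pi_j\le\Pi_{j-1}(1+K\Pi_j/Q)$. That is, $1/\Pi_j\ge1/\Pi_{j-1}-K/Q$, with
$\Pi_0=1$.
\end{proof}

If we use only the letters $A$, all of weight $K$, then \eqref{costA} with
$T=N(x)$ gives $\|A(x,S)\|\le rK/(Q-rK)$ for $x\notin S$. For $K$ near $1$ this
is a contraction whenever $Q>2r$. The letters $D$ will take us further.

Both of the remaining proofs use the {\em simple walk} $(\omega_t)$. It steps to
each neighbor with probability $1/r$ and dies with the remaining probability.
Its transition matrix $\mathsf P$ is symmetric and has norm at most $1$. I write
$\tau_S$ for the first time $t\ge0$ at which $\omega_t\in S$, with
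$\tau_S=\infty$ if there is none.

\section{Graphs with Few Four-Cycles}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $Q\ge3r/2$ and $\mu=19/20$. Since $e^{2/3}-1<\mu$, we can fix $K\in(1,3/2)$
with $(e^{2K/3}-1)/K\le\mu$. Put $u(x,S)=\Ex_x\,\mu^{\tau_S}$. This function is
nondecreasing and subadditive in $S$, equals $1$ for $x\in S$, and satisfies
\begin{equation}\label{harm}
 u(x,S)=\frac\mu r\sum_{y\in N(x)}u(y,S)\le\mu\qquad(x\notin S).
\end{equation}
For all real $t$,
\[
 60\bigl[(1-\mu t)-\tfrac23(1+\mu t)(1-t)\bigr]=20-55t+38t^2>0,
\]
because the discriminant is $-15$. By continuity we can fix small
$\alpha,\eta\in(0,1)$ such that
\begin{equation}\label{gain}
 \tfrac23\,(1+\mu t+2\eta)\Bigl(\frac{1-t}{1-\mu t}\Bigr)^{1-\alpha}\mu^{-\alpha}<1
 \qquad(0\le t\le1).
\end{equation}
With $C=4/[(1-\mu)\eta]$, choose the admissible weights
\[
 a(x,S)=K,\qquad d(x,R,X)=C\,[1-u(x,R)]^{1-\alpha}\,u(x,X)^\alpha .
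\]
Below, $o(1)$ denotes a quantity that tends to zero with $p$, uniformly in $G$,
$r$, $q$ and all choices of vertices, sets and orders.

{\em Step 1: Returns are rare.} List $N(x)$ in any order, and put
$\ell_j=\sum_{t\ge1}\mu^t(\mathsf P^t\one_{N[x]})(y_j)$, so that
$u(y_j,B_j)\le\ell_j$. The hypothesis says that the vector
$\mathsf P\one_{N(x)}$ has squared Euclidean length at most $pr$. By
Cauchy--Schwarz, $r^{-1}\sum_j\ell_j\le19\sqrt{2p}$. Since
$A(y,B)\equiv-D(y,\emptyset,B)$, we have $\sigma(y_j,B_j)\le C\ell_j^\alpha$. By
concavity,
\begin{equation}\label{rare}
 \frac1r\sum_j\bigl[\ell_j+\sigma(y_j,B_j)\bigr]=o(1).
\end{equation}

{\em Step 2: The letters $A$.} Let $\xi=\max_{x,S}(\|A(x,S)\|-u(x,S))^+$. Then
$\xi\le K$, and pairs with $x\in S$ contribute zero. Fix $x\notin S$, and order
$N(x)$ so that $u(y_j,S)$ is nonincreasing in $j$. For any $S_j\subseteq S$,
\[
 \gamma_j(S_j)\le K+\sigma(y_j,B_j),\qquad
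 Q\|\Gamma_j(S_j)\|\le u(y_j,S)+\ell_j+\xi+\sigma(y_j,B_j).
\]
For any index set $J$, expand $\prod_{j\in J}[1+\Gamma_j(S_j)]-1$ and apply
Lemma~\ref{lemProd} with $U=V$. Use the second bound for the last factor of each
term, and the first bound for the others. By \eqref{rare},
\begin{align}
 \Bigl\|\prod_{j\in J}[1+\Gamma_j(S_j)]-1\Bigr\|
 &\le\sum_j\frac2{3r}\Bigl(1+\frac{2K}{3r}\Bigr)^{j-1}[u(y_j,S)+\xi]+o(1)\notag\\
 &\le u(x,S)+\mu\xi+o(1).\label{side}
\end{align}
For the last line, pad the nonincreasing sequence $u(y_j,S)+\xi$ with zeros to
length $r$. Its coefficients increase and have sum at most $\mu$, so Chebyshev's
sum inequality and \eqref{harm} apply. Now \eqref{expA} and \eqref{side} give
$\xi\le\mu\xi+o(1)$, so $\xi=o(1)$. For small $p$, therefore, $\|A(x,S)\|<K$ for
all $x$ and $S$.

{\em Step 3: The letters $D$.} Suppose $d(x,R,X)>0$, so that $x\notin R$. If
$u(x,X)\ge\eta$, then $\|D(x,R,X)\|\le2K<4\le d(x,R,X)$. Otherwise $x\notin X$.
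Put $t=u(x,R)/\mu\in[0,1]$. In \eqref{expD}, bound the products by \eqref{side}
with $S=R\cup X$, and keep the letter $D$ that stands to their right. H\"older's
inequality and \eqref{harm} give
\begin{align*}
 \|D(x,R,X)\|&\le\tfrac23\,[1+\mu t+\eta+o(1)]\ \frac1r\sum_jd(y_j,R,X)\\
 &\le\tfrac23\,[1+\mu t+\eta+o(1)]\ C(1-t)^{1-\alpha}[u(x,X)/\mu]^\alpha .
\end{align*}
For small $p$ this is less than $d(x,R,X)$, by \eqref{gain}.
\end{proof}

\section{A Bound Below $2r$ for All Graphs}\label{sec6}

A component $K_{r+1}$ contributes only the zeros $0,1,\dots,r$, so assume that
$G$ has none. At $Q=2r$ and $K=1$, the bound of Lemma~\ref{lemBasic} becomes
\begin{equation}\label{kappa}
 \kappa_j=\frac{2r}{2r-j}=\prod_{i=1}^j\Bigl(1+\frac{\kappa_i}{2r}\Bigr)\le2
 \qquad(0\le j\le r).
\end{equation}
The proof perturbs around these values.

For vertices $w,b$, let $m(w,b)=|N(b)\setminus N[w]|/r$ if $b\notin N[w]$, and
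$m(w,b)=0$ otherwise. Given $x$, put
\[
 m_w=\frac1r\sum_{b\in N(x)}m(w,b)\quad(w\in N[x]),\qquad
 \bar m(x)=\frac1r\sum_{w\in N(x)}m_w .
\]
Note that $m_x=0$, and that $m(w,x)=0$ for $w\in N[x]$. Call $x$ {\em dense} if
$r\ge r_0$ and $\bar m(x)\le10^{-3}$, where $r_0\ge50$ is an absolute constant
fixed in the next proof. Thus most pairs of neighbors of a dense vertex of
degree $r$ are adjacent or have nearly the same neighborhood.

For $b\notin R$, let $h(b,R,X)$ be the probability that the simple walk from $b$
has $\tau_X<\infty$ and avoids $R\cup\{b\}$ at the times $1,\dots,\tau_X$.

\begin{lemma}\label{lemOrder}
There is an absolute constant $\delta>0$ such that the neighbors of any
non-dense vertex $x$ can be listed as $y_1,\dots,y_k$ with
\[
 \kappa_k-\frac1{4r^2}\sum_{i<j}g_{ij}\le2-\delta,\qquad\text{where}\quad
 g_{ij}=\bigl[\kappa_{i+1}-2h(y_i,B_i,N(y_j))\bigr]^+ .
\]
\end{lemma}

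\begin{proof}
First let $r<r_0$. If $k<r$, then $\kappa_k\le2-2/(r+1)$. If $k=r$, then $x$ has
two nonadjacent neighbors; list them last. The walk from $y_{r-1}$ steps to $x$
with probability $1/r$, so $g_{r-1,r}\ge2/r$.

Now let $r\ge r_0$, so that $\bar m(x)>10^{-3}$. Put $\beta=10^{-6}/32$. If
$k\le(1-\beta/2)r$, then $\kappa_k\le2/(1+\beta/2)$ and we are done. So assume
$k>(1-\beta/2)r$.

Fix $w\in N(x)$ and let $T=N(x)\setminus N[w]$. For $b\in T$, let $\pi(w,b)$ be
the probability that the walk from $b$ dies or returns to $T$ before reaching
$N[w]$. For other $b$ put $\pi(w,b)=0$. I claim that
\begin{equation}\label{flux}
 \sum_b\pi(w,b)\ge r\,m_w^2/8 .
\end{equation}
Let $\Omega$ consist of the vertices in the component of $x$ that lie outside
$T\cup N[w]$. Every component of $G[\Omega]$ has an edge leaving $\Omega$, so the
restriction $\mathsf P_\Omega$ has norm less than $1$. Hence
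$\mathsf G=(1-\mathsf P_\Omega)^{-1}$ is positive definite. Let $f$ and $f'$ be
the restrictions of $\mathsf P\one_T$ and $\mathsf P\one_{N[w]}$ to $\Omega$.

Start one walk from each $b\in T$. The expected number that survive the first
step and land outside $N[w]$ is $rm_w$. Of these, an expected number
$J=(f,\mathsf Gf')$ go on to reach $N[w]$ before $T$, and the rest die or return.
Thus $\sum_b\pi(w,b)\ge rm_w-J\ge(f,\mathsf Gf)$. Also
$(f',\mathsf Gf')\le|N[w]|\le2r$, since the entries of $\mathsf Gf'$ are
probabilities. Cauchy--Schwarz gives $J^2\le2r(rm_w-J)$. Considering the cases
$J\le rm_w/2$ and $J>rm_w/2$, we obtain \eqref{flux}.

By \eqref{flux} and convexity, the average of $\pi(w,b)$ over ordered pairs of
distinct neighbors of $x$ is at least $\bar m(x)^2/8\ge4\beta$. Order $N(x)$
uniformly at random, and consider positions $(1-\beta)r\le i<j\le k$. Given $y_i$
and $y_j$, any other neighbor of $x$ lies in $B_i$ with probability
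$(i-1)/(k-2)\ge1/2$. Apply this to the vertex at which the walk from $y_i$
returns to $N(x)\setminus N[y_j]$, if that vertex is not $y_i$ itself. It follows
that $\Ex\,h(y_i,B_i,N(y_j))\le1-2\beta$. As $\kappa_{i+1}\ge2-2\beta$, we get
$\Ex\,g_{ij}\ge2\beta$. Choose $r_0$ so large that there are at least
$\beta^2r^2/10$ such pairs $(i,j)$. Then some ordering has
$\sum g_{ij}\ge\beta^3r^2/5$.
\end{proof}

Fix such an ordering at each non-dense vertex, and any ordering at each dense
one. Define the {\em blocking walk} on states $(x,R)$ as follows. A state with
$x\in R$ is dead. From any other state, the walk moves to $(y_j,R\cup B_j)$ with
probability $1/r$ for each neighbor $y_j$ of $x$, and dies with the remaining
probability. Its position follows the simple walk until it dies. It is a random
descent of the pruned self-avoiding-walk tree of \cite{ScottSokal,Weitz}. Let $H$
be the number of dense vertices that it visits while alive, counting the start.

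\begin{lemma}\label{lemTrap}
From any state, $\Pr(H>3l)\le(6/7)^l$ for all integers $l\ge0$. In particular
$\Ex H\le21$.
\end{lemma}

\begin{proof}
Start at a live state $(x,R)$ with $x$ dense, and let $\nu$ be the probability of
being dead after three steps. By the Markov property it suffices to show that
$\nu\ge1/7$.

Let $t\in\{2,3\}$. If $\omega_t\in N(x)$ equals or precedes $\omega_1$ in the
ordering at $x$, then the blocking walk is dead by time $t$. Reversal of
$\omega_1,\dots,\omega_t$ therefore shows that $\Pr(\omega_t\in N(x))\le2\nu$.

Now run the simple walk from $x$ for two steps, to $b$ and then $y$, and
independently for one step, to $w$. The probability that both walks survive and
that $b,y\notin N[w]$ is $\bar m(x)$. If this event fails, then one of the two
walks dies, or $b$ is adjacent to $w$, or $y$ is adjacent to $w$. Each death has
probability at most $\nu$. The last two events have probabilities
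$\Pr(\omega_2\in N(x))$ and $\Pr(\omega_3\in N(x))$. Hence
$6\nu\ge1-\bar m(x)\ge6/7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\eps>0$ be a small absolute constant and let $Q\ge(2-\eps^2)r$. All
constants implied by $O(\cdot)$ are absolute. For the blocking walk started at
$(x,R)$, put $\varphi(x,R)=\Ex H$ and
\begin{align*}
 a(x,R)&=1+\eps^2+\eps\,\varphi(x,R),\\
 d(x,R,X)&=(2+23\eps)\,
 \Ex\bigl[(1+C\eps)^{H_X};\ \text{the walk reaches $X$ alive}\bigr].
\end{align*}
Here $H_X$ counts the dense vertices visited strictly before reaching $X$, and
$C$ is an absolute constant fixed in Step~1. These weights are admissible:
enlarging $R$ can only kill the walk sooner, and a shortest path from $x$ to $X$
in $G-R$ has no chords, so the walk can follow it alive. For $x\notin R\cup X$,
conditioning on the first step gives
\begin{equation}\label{drec}
 d(x,R,X)=\frac{1+C\eps\,\one[x\text{ dense}]}r\sum_jd(y_j,R\cup B_j,X).
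\end{equation}

If $x\in S$, then $\|A(x,S)\|\le1<a(x,S)$. If $x\in X\setminus R$, then
$D(x,R,X)=A(x,R)+\theta_x$, so $\|D(x,R,X)\|\le2+22\eps<d(x,R,X)$. It remains to
treat $A(x,S)$ with $x\notin S$, and $D(x,R,X)$ with $x\notin R\cup X$.

{\em Step 1: The letters $D$ at a dense vertex.} Since $a=1+O(\eps)$,
Lemma~\ref{lemBasic} shows that for $|B|\le r$ the excess
\[
 \chi(y,B)=\bigl[1+\sigma(y,B)-\kappa_{|B|}\bigr]^+
\]
is $O(\eps)$. By \eqref{gamma}, for every list of length at most $r$,
\begin{equation}\label{crude}
 \gamma_j(S)\le\kappa_j+\eps^2+\eps\varphi(y_j,S\cup B_j)+\chi(y_j,B_j)
 =\kappa_j+O(\eps).
\end{equation}
So the product in \eqref{costD} is at most $2+O(\eps)$, by \eqref{kappa}. These
estimates do not involve $C$. Fix $C$ large enough; then \eqref{drec} gives
$\|D(x,R,X)\|<d(x,R,X)$ at every dense vertex.

{\em Step 2: Both kinds of letter at a non-dense vertex $x$.} By
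Lemma~\ref{lemTrap}, $\Ex(1+C\eps)^H=1+O(\eps)$. Hence
$d(b,R,X)\le2h(b,R,X)+O(\eps)$ for $b\notin R$.

List $N(x)$ as in Lemma~\ref{lemOrder}. To bound $\sigma(y_j,B_j)$, apply
\eqref{costA} at the vertex $y_j$, with $S'=N(y_j)$ and with $T=B_j$ listed as
$x,y_1,\dots,y_{j-1}$. The vertex $y_i$ is in position $i+1$, and its factor
involves the letter $D(y_i,B_i\cup\{y_j\},N(y_j))$. By \eqref{gamma} and
\eqref{crude}, the corresponding $\gamma$ is at most
$\kappa_{i+1}-g_{ij}+O(\eps)$. We have
$\prod_i(1+s_i-t_i)\le\prod_i(1+s_i)-\sum_it_i$ whenever $0\le t_i\le s_i$.
Therefore
\[
 1+\sigma(y_j,B_j)\le\kappa_j-\frac1{2r}\sum_{i<j}g_{ij}+O(\eps).
\]
Insert this in \eqref{gamma} at $x$, and use the same product inequality again.
By Lemma~\ref{lemOrder},
\[
 \prod_j\Bigl(1+\frac{\max_S\gamma_j(S)}Q\Bigr)\le2-\delta+O(\eps)<2-\eps^2
\]
for small $\eps$. Now \eqref{costA} gives $\|A(x,S)\|<1<a(x,S)$, while
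\eqref{costD} and \eqref{drec} give $\|D(x,R,X)\|<d(x,R,X)$.

{\em Step 3: The letters $A$ at a dense vertex $x$.} For any list of length
$l\le r$, \eqref{crude} and \eqref{kappa} imply
\begin{equation}\label{linear}
 \prod_{j=1}^l\Bigl(1+\frac{\gamma_j(S)}Q\Bigr)\le\kappa_l+
 \frac1r\sum_{j=1}^l\bigl[\eps\varphi(y_j,S\cup B_j)+\chi(y_j,B_j)\bigr]+O(\eps^2).
\end{equation}
I first use this to bound the excesses inside $N[x]$. Let $k=|N(x)|$. For
$1\le l\le k$, let $f_l$ be the maximum of $[\chi(w,B)-21\eps m_w]^+$ over
$w\in N[x]$ and $B\subseteq N[x]\setminus\{w\}$ with $|B|=l$. Apply \eqref{costA}
and \eqref{linear} at $w$, with $T=B$ and $S'=N(w)$. Each $\varphi$ that appears
is of the form $\varphi(b,R)$ with $b\in B$ and $R\supseteq N[w]$. By
Lemma~\ref{lemTrap}, it is at most $1+21\,m(w,b)$. The excess that appears for
the vertex $b$ in position $j$ is at most $f_j+21\eps m_b$. Hence
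\[
 f_l\le\eta+\frac1r\sum_{j=1}^l(\eps+f_j),\qquad
 \eta=21\eps\,\bar m(x)+O(\eps^2).
\]
Put $\Sigma_l=\eps+\eta+r^{-1}\sum_{j\le l}(\eps+f_j)$. Then
$\Sigma_l\le\Sigma_{l-1}+\Sigma_l/r$, and so
\[
 \frac1r\sum_{j=1}^kf_j\le(\eps+\eta)\bigl[(1-1/r)^{-k}-1\bigr]-\frac{\eps k}r
 \le0.75\,\eps+1.75\,\eta .
\]
The last step holds because the middle expression increases with $k$, and
$(1-1/r)^{-r}\le2.75$ for $r\ge50$. Since $\bar m(x)\le10^{-3}$, the list of
neighbors of $x$ satisfies
\[
 \frac1r\sum_j\chi(y_j,B_j)\le0.75\,\eps+2.75\,\eta\le0.81\,\eps+O(\eps^2).
\]
Because $x$ is dense, $r^{-1}\sum_j\varphi(y_j,S\cup B_j)=\varphi(x,S)-1$. So
\eqref{costA} with $T=N(x)$, together with \eqref{linear}, gives
\[
 \|A(x,S)\|\le1+\eps\,\varphi(x,S)-0.19\,\eps+O(\eps^2)<a(x,S)
\]
for small $\eps$.

Every proper letter now satisfies $\|L\|<\wt(L)$. Thus $P_G(q)\ne0$, and the
theorem holds with $c=2-\eps^2$.
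\end{proof}

\section{Some Open Questions}\label{sec7}

Theorem~\ref{thm1} shows that $2$ is not the optimal constant, but it stays far
from the value near $1.6$ that Royle's conjecture predicts. The small gain comes
from Lemma~\ref{lemOrder}, which uses only the last few neighbors in each list.
Moreover, all the estimates above depend on $q$ only through $|q|$. I expect that
a sharp bound will have to use the phase of $q$ as well.

For graphs of girth at least five, can the constant $3/2$ in Theorem~\ref{thm2}
be replaced by $1+o(1)$ as $r\to\infty$? In the complex antiferromagnetic regime,
are the complete graphs with $v_e=-2$ asymptotically extremal, so that the
optimal constant is $1/(1-\sin\vartheta)$?

Finally, Sokal's bound tolerates one vertex of arbitrary degree, and Shrock and
Tsai proposed replacing the degree by the largest edge-connectivity between two
vertices (see \cite[Sections 3 and 4]{SokalAllThat}). The expansions of
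Section~\ref{sec4} run over whole neighborhoods. It would be interesting to know
whether a constant below $2$ survives under these weaker hypotheses.

\end{document}
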